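\documentclass[leqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Blow-up for the kinetic MMT equation]{Finite-time blow-up for the kinetic
Majda--McLaughlin--Tabak equation with smooth compactly supported data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The kinetic Majda--McLaughlin--Tabak equation is the four-wave kinetic equation on the line with
dispersion law $|k|^{1/2}$. We construct nonnegative smooth compactly supported data whose
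solution becomes unbounded in finite time. This is done for every interaction exponent
$-1/8<\beta\le 0$, including the standard case $\beta=0$. The proof uses an additive law hidden in
the resonances, a chain of Bohr sets each of which amplifies the next, and a majorizing kernel for
the gain term. The solution becomes unbounded near $k=0$, yet no wave action condenses there.
\end{abstract}
\maketitle

\section{Introduction}

The kinetic Majda--McLaughlin--Tabak (MMT) equation
\begin{multline}\label{eq:mmt}
\partial_t n=\iiint |kk_ak_bk_c|^{2\beta}\,\big(n_an_bn_c+nn_an_b-nn_an_c-nn_bn_c\big)\\
\times\delta(k+k_c-k_a-k_b)\,\delta(\omega+\omega_c-\omega_a-\omega_b)\,dk_a\,dk_b\,dk_c
\end{multline}
governs the wave action spectrum $n(t,k)\ge0$ in the basic one-dimensional model of weak
turbulence. Here $k\in\R$, $\omega=|k|^{1/2}$, and $n_a=n(t,k_a)$. As usual the trivial resonances
$\{k,k_c\}=\{k_a,k_b\}$, on which the integrand vanishes, are omitted. Let $Y$ be the space of
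continuous functions on $\R\setminus\{0\}$ with finite norm $\sup_k(1+|k|)^4|n(k)|$. For
$-1/8<\beta\le0$ the equation is locally well posed in $Y$. We prove that it is not globally well
posed, even for test functions.

\begin{theorem}\label{th:main}
Let $-1/8<\beta\le0$. There is a nonnegative $n_0\in C_c^\infty(\R)$ whose maximal solution of
\eqref{eq:mmt} in $Y$ has a finite lifespan $T^*$. The solution is a Schwartz function for each
$t<T^*$, and $\|n(t)\|_Y\to\infty$ as $t\to T^*$.
\end{theorem}

Equation \eqref{eq:mmt} is associated with the dispersive equation
$i\partial_tu=|\partial_x|^{1/2}u+|\partial_x|^\beta(||\partial_x|^\beta u|^2|\partial_x|^\beta u)$,
which Majda, McLaughlin and Tabak \cite{MMT} introduced in order to test the predictions of weak
turbulence theory. When $\beta=0$ this is the cubic Schr\"odinger equation with the dispersion of
deep water. The physical literature is surveyed in \cite{ZDP}, and the cascades of the kinetic
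equation itself are studied in \cite{TKO}.

The local Cauchy theory of the kinetic MMT equation is due to Germain, La and Zhang \cite{GLZ}; for
higher dimensions see \cite{GIT}. To our knowledge it was not known whether smooth solutions of
\eqref{eq:mmt} can break down. For the kinetic equation of the three-dimensional cubic
Schr\"odinger equation, Escobedo and Vel\'azquez \cite{EV} proved blow-up and condensation of
isotropic solutions, and Luo and Liu \cite{LL} study condensation for quasilinear kernels in the
isotropic setting. The method of \cite{EV} rests on a monotonicity formula that comes from
symmetrizing over three freely varying frequencies. In dimension one only two frequencies vary
freely, and that symmetrization is not available. The mechanism found here is arithmetic instead.

Section \ref{sec:2} describes the resonances, the local theory and the idea of the construction.
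Theorem \ref{th:main} is proved in Section \ref{sec:3}. In Section \ref{sec:4} we show that every
$L^q$ norm with $q>2$ diverges near $k=0$, although there is no condensation.

\section{Background and motivation}\label{sec:2}

Put $\sigma=1+8\beta\in(0,1]$ and $\br p=1+|p|$. We regard $n$ as a function of
\[ p=\sgn(k)\,|k|^{-1/2}, \]
so that $k\to0$ corresponds to $|p|\to\infty$. The norm of $Y$ is then equivalent to
$\sup|n|/\rho$, where $\rho(p)=\min(1,|p|^8)$.

For $S>0$ the function $x\mapsto|x|^{1/2}+|S-x|^{1/2}$ decreases on $(-\infty,0]$ and increases on
$[0,S/2]$. A nontrivial resonance $k_1+k_2=k_3+k_4$, $\omega_1+\omega_2=\omega_3+\omega_4$ therefore
consists of a pair of equal signs, say $k_1,k_2$, and a pair of opposite signs which it determines.
Direct substitution shows that the second pair is given by
\begin{equation}\label{eq:add}
p_1+p_2+p_3=0,\qquad \frac1{p_4}=\frac1{p_1}+\frac1{p_2}+\frac1{p_3}.
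\end{equation}
This is a form of the rational parametrization of Dyachenko and Zakharov \cite{DZ}. We always order
the first pair so that $0<p_1/p_2\le1$, and we call $(p_1,\dots,p_4)$ a \emph{quartet}. With
$Q=p_1^2+p_1p_2+p_2^2$,
\begin{equation}\label{eq:order}
\tfrac23|p_1|\le|p_4|\le|p_1|\le|p_2|\le|p_3|\le2|p_2|,\qquad p_1-p_4=p_1^3/Q.
\end{equation}

For $o\in\{1,2,3,4\}$ let $C_o(p)$ be the curve of quartets with $p_o=p$. It carries the measure $ds$
defined by $dp_1dp_2=ds\,dp_o$. After multiplying time by a constant, \eqref{eq:mmt} becomes
\begin{gather}
\partial_tn=G(n)+\gamma n,\label{eq:split}\\
G(n)(p)=\sum_o\int_{C_o(p)}K_o\prod_{a\ne o}n(p_a)\,ds,\qquad
\gamma(p)=\sum_o\sum_{\{b,c\}\not\ni o}\pm\int_{C_o(p)}K_o\,n(p_b)n(p_c)\,ds.\nonumber
\end{gather}
The sign is $+$ exactly when $\{b,c\}$ is $\{1,2\}$ or $\{3,4\}$, and
\[ K_o=|p_o|^3\,|p_1p_2p_3p_4|^{-4\beta}\,|p_1p_2|^{-3}\,(|p_3|+|p_4|)^{-1}. \]

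We call $1$ and $4$ \emph{partners}, and likewise $2$ and $3$. Partners have comparable moduli. The two
indices other than $o$ and its partner form the \emph{remote couple}. Its size is represented by
$p_*$, where $p_*=p_1$ if $o\in\{2,3\}$ and $p_*=p_2$ if $o\in\{1,4\}$. From \eqref{eq:order},
\begin{equation}\label{eq:K}
K_o\le C|p_*|^{-2-\sigma}|p_2|^{-\sigma}\le C\max(1,|p_*|^{-4})\,\br{p_2}^{-\sigma/2}\br{p_o}^{-\sigma/2}.
\end{equation}
The \emph{speed} $|dp_a/ds|$ along $C_o(p)$ is the Jacobian of $(p_o,p_a)$ with respect to
$(p_1,p_2)$. Since $\partial p_4/\partial p_i=p_4^2(p_i^{-2}-p_3^{-2})$, every $p_a$ is monotone along
the curve, and
\begin{equation}\label{eq:speed}
\Big|\frac{dp_a}{ds}\Big|\asymp
\begin{cases}(p_1/p_2)^3&\text{if }\{o,a\}=\{1,4\},\\
1-p_1/p_2&\text{if }\{o,a\}=\{3,4\},\\
1&\text{otherwise.}\end{cases}
\end{equation}
In particular $ds\asymp|dp_*|$. We call $\{|p_2|\le2|p_1|\}$ the \emph{fold region}.

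\begin{prop}\label{pr:local}
Every nonnegative $n_0\in Y$ has a unique maximal solution $n\in C^1([0,T^*);Y)$. It is nonnegative,
and $\|n(t)\|_Y\to\infty$ if $T^*<\infty$. Each integral in $\gamma(p)$ is at most
$C\|n\|_Y^2\br p^{-\sigma}$. If $n_0$ is a Schwartz function of $k$ vanishing to infinite order at
$k=0$, then so is $n(t)$ for all $t<T^*$.
\end{prop}

\begin{proof}
Any two indices $b,c\ne o$ include a remote one, so \eqref{eq:K} gives
\[ \int_{C_o(p)}K_o\,\rho(p_b)\rho(p_c)\,ds\le
C\int_0^\infty\frac{\rho(x)\,dx}{x^{2+\sigma}\max(x,|p|)^{\sigma}}\le C\br p^{-\sigma}. \]
This bounds $\gamma$. In $G$ we estimate the factor at the partner of $o$ by its supremum. Thus the
right side of \eqref{eq:split} is a bounded trilinear map on $Y$, and the equation is an ordinary
differential equation in that space. The same estimate holds with a weight $|p|^m$, $m\in\R$, on the
output and on one input. By homogeneity, $p\partial_p$ obeys the Leibniz rule on this map, up to a
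multiple of the map itself. Gronwall's inequality and induction therefore propagate all the norms
$\||p|^m(p\partial_p)^ln\|_Y$.

Finally, with $\gamma$ regarded as known, $n$ is the unique solution of
\begin{equation}\label{eq:duhamel}
u(t)=n_0\,e^{\int_0^t\gamma}+\int_0^te^{\int_{t'}^t\gamma}\,G(u(t'))\,dt'.
\end{equation}
The Picard iterates starting from $0$ are nonnegative, so $n\ge0$ by local contraction and
continuation. They then stay below $n$, and increase to $n$ on all of $[0,T^*)$.
\end{proof}

The idea of the construction comes from the first identity in \eqref{eq:add}. A packet
$A_j\Phi_j$ near $p=(-2)^j$ creates a growth rate near $(-2)^{j+1}$ that is essentially
$A_j^2\,\Phi_j*\Phi_j$. A tiny packet placed where this convolution is almost maximal is amplified, and
in turn amplifies a third. The fourth wave $p_4$ would ordinarily stop the process. We prevent this by
supporting $\Phi_j$ on a Bohr set. Such a set is nearly closed under addition, whereas the curved
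relation for $p_4$ scatters it. Since $|k|=p^{-2}$, the packets accumulate at $k=0$. For the datum to be
smooth there, the late packets must be extremely small, so the earlier ones must not contaminate their
positions. Conservation of momentum protects them, because $4^{-j}$ is not an integer combination of
larger powers of $4$.

Several of the tools have a history. Transfer along a designed chain of resonant quartets appears in
\cite{CKSTT}, and blow-up through layers that amplify one another appears in \cite{CMZ}. The
approximate invariance of a Bohr set under a smaller one is a device of Bourgain \cite{B}. Picard
iterates are controlled by a positive supersolution of the nonlinear term, a \emph{majorizing kernel},
as was done for the Navier--Stokes equations in \cite{LS,BCD}. The final step is a chain of estimates
in which squaring outweighs a loss at every scale; compare the chaining argument of \cite{OO}.

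\section{Main theorem}\label{sec:3}

The construction starts from a large integer $J$, which is chosen last. Constants may depend on
$\beta$ but never on $J$, and all statements are for $J$ sufficiently large. Put
\[ z_j=(-2)^j,\qquad d_j=e^{-j^3}, \]
and for $j\ge J$ let $B_j\subset D_j$ be the closed intervals about $z_j$ of radii $2d_j$ and
$4d_{j-1}$.

\subsection{The packets}
Let $\tau_\nu=2^{-4^\nu}$ for $\nu\ge0$, and define
\[ N(x)=\max\Big(|x|,\ \sup_\nu\tau_\nu^{1/128-1}\dist(x,\tau_\nu\Z)\Big),\qquad E(d)=\{x:N(x)\le d\}. \]
The function $N$ is even and subadditive, and $N(x)\le|x|^{1/128}$ for $|x|\le1$. In particular it is
continuous.

\begin{lemma}\label{le:bohr}
For $0<d'\le d\le1/100$ we have $C^{-1}(d'/d)^C\le|E(d')|/|E(d)|\le Cd'/d$.
\end{lemma}

\begin{proof}
For the lower bound it suffices to show that $|E(2d)|\le C|E(d)|$. The terms of $N$ with
$\tau_\nu\le(2d)^{128}$ never exceed $d$. On $|x|\le4d$, the terms with $\tau_\nu\ge8d$ combine with
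$|x|$ into a single multiple of $|x|$. Only boundedly many other terms remain. Each of these
expressions is the absolute value of a signed quantity, which ranges over $[-2d,2d]$ on $E(2d)$.
Divide each range into four equal intervals. This partitions $E(2d)$ into boundedly many sets, each
contained in a translate of $E(d)$.

For the upper bound choose $x_u$ with $N(x_u)=3ud'$ for the integers $0\le u\le(d-d')/(3d')$. The sets
$x_u+E(d')$ are disjoint subsets of $E(d)$.
\end{proof}

\begin{definition}
Let $\phi_j$ be the convolution of $(1-N/d_j)_+$ with a standard even mollifier supported in
$|x|\le(d_j/4)^{128}$. Put
\[ v_j=\|\phi_j\|_2^2,\qquad \Phi_j(p)=v_j^{-1/2}\phi_j(p-z_j),\qquad F=\sum_{j\ge J}\Phi_j. \]
\end{definition}

In this section all $L^q$ norms refer to $dp$. The function $\phi_j$ is even, is supported in
$E(2d_j)$, and is at least $1/4$ on $E(d_j/2)$. It satisfies $|\phi_j(x+y)-\phi_j(x)|\le N(y)/d_j$. Hence
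Lemma \ref{le:bohr} gives, for $J\le i\le j$,
\begin{gather}
\|\Phi_j\|_q\asymp v_j^{1/q-1/2},\qquad d_j^C\le v_j\le4d_j,\qquad
C^{-1}(d_j/d_i)^C\le v_j/v_i\le Cd_j/d_i,\label{eq:vol}\\
\|\Phi_j(\cdot+y)-\Phi_j\|_2\le Ce^{-j^2}\quad\text{for }y\in E(2d_{j+1}).\label{eq:inv}
\end{gather}
Two consequences of \eqref{eq:order} will be used repeatedly.
\begin{enumerate}
\item[(O1)] If $p_2,p_3\in\supp F$, then the quartet is in the fold region. Indeed these points have
opposite signs, so they belong to different packets.
\item[(O2)] If $p_1,p_4\in\supp F$, then they belong to the same $B_m$. The formula for $p_1-p_4$ then
gives $|p_2|\ge d_m^{-1/2}$.
\end{enumerate}

The next lemma expresses the scattering of the fourth wave.

\begin{lemma}\label{le:pair}
There is $c_0\in(0,1)$ with the following property. Let $o,b,c$ be distinct, let $i,j\ge J$, and put
$m=\max(i,j)$, $l=\min(i,j)$ and
\[ I_o=\sup_p\int_{C_o(p)}\Phi_i(p_b)\,\Phi_j(p_c)\,\br{p_2}^{-\sigma/2}\,ds. \]
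Then $I_o\le C(d_m/d_l)^{1/2}$ if $4\notin\{o,b,c\}$, and $I_o\le d_m^{c_0}$ if $4\in\{o,b,c\}$.
\end{lemma}

\begin{proof}
Whenever the variable carrying $\Phi_m$ has speed comparable to $1$,
\begin{equation}\label{eq:crude}
I_o\le C\|\Phi_m\|_1\|\Phi_l\|_\infty\le C(d_m/d_l)^{1/2}.
\end{equation}
This proves the first assertion. Now let $4\in\{o,b,c\}$. If $\{b,c\}=\{1,4\}$, then (O2) and the
Cauchy--Schwarz inequality give $I_o\le Cd_m^{\sigma/4}$. Otherwise \eqref{eq:order} and (O1) show that
all four moduli lie in $[1,2^{m+2}]$ on the support of the integrand.

Let $\epsilon_0>0$ be a small constant. If $l\le(1-\epsilon_0)m$, then $\Phi_m$ is evaluated at $p_2$ or
$p_3$, outside the fold region. So \eqref{eq:crude} applies and gives $I_o\le Cd_m^{\epsilon_0/2}$.
Assume from now on that $l>(1-\epsilon_0)m$.

Label the indices so that $c=4$ if $o\ne4$, and $b\in\{1,2\}$ if $o=4$. Write $t=p_b$ and $p_c=f(t)$,
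continuing the curve past $p_1=p_2$ by \eqref{eq:add}. We claim that, unless the integrand vanishes
identically,
\begin{equation}\label{eq:curv}
2^{-Cm}\le|f''(t)|\le2^{Cm},\qquad ds\le2^{Cm}|dt|,\qquad\text{for }|t-z_i|\le5d_i.
\end{equation}
If $o\ne4$, then $f(t)=p-p^3/(p^2+pt+t^2)$, so $|f''|=6p^2|p_1p_2p_3|/Q^3$. If $o=4$, we may take $p>0$.
Let $y(t)$ be the member of $\{p_1,p_2\}$ other than $t$, so that $1/t+1/y-1/(t+y)=1/p$. Then $y'<0$ and
\[ \Big(\frac1{y^2}-\frac1{(t+y)^2}\Big)\frac{y''}2
=\frac1{t^3}+\frac{y'^2}{y^3}-\frac{(1+y')^2}{(t+y)^3}\ge\frac1{t^3}-\frac1{(t+y)^3}. \]
Here $f$ is $y$ or $-t-y$. These formulas and \eqref{eq:speed} give \eqref{eq:curv}, and also the bound
$2^{Cm}$ for first derivatives, as long as the moduli lie in $[1/2,2^{m+3}]$. The interval in
\eqref{eq:curv} is much too short for them to leave that range.

Choose $\tau=\tau_\nu$ with $d_m^{32}<\tau\le d_m^8$. Put $L=\lfloor\tau^{-5/8}\rfloor$ and
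$R=\lfloor d_m^{-1/5}\rfloor$, and let $S$ be the set of $t$ with $\Phi_i(t)\Phi_j(f(t))\ne0$. Since
$z_j\in\tau\Z$ and $d_j\le d_m^{1/2}$,
\[ \dist(f(t)/\tau,\Z)\le2d_j\tau^{-1/128}\le2d_m^{1/4}\le1/(2R)\qquad(t\in S). \]
For an integer $0\le u<L$, the number $u\tau$ is a multiple of every $\tau_{\nu'}$ with $\nu'\ge\nu$, so
$N(u\tau)\le L\tau/\tau_{\nu-1}\le\tau^{1/8}\le d_m$. Consequently
\begin{equation}\label{eq:avg}
L|S|=\int_{z_i+E(3d_i)}\#\{0\le u<L:\ t+u\tau\in S\}\,dt.
\end{equation}
Van der Corput's estimate \cite[Theorem 2.2]{GK} states that if $\mu\le|\varphi''|\le A\mu$ on an
interval of length $L$, then the sum of $e^{2\pi i\varphi(u)}$ over its integers is
$O(AL\mu^{1/2}+\mu^{-1/2})$. Apply it to the multiples of $\varphi(u)=f(t+u\tau)/\tau$. Majorizing by
the Fej\'er kernel, we bound the cardinality in \eqref{eq:avg} by
\[ \frac CR\sum_{|w|<R}\Big|\sum_{0\le u<L}e^{2\pi iw\varphi(u)}\Big|
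\le\frac{CL}R+2^{Cm}\big(L(R\tau)^{1/2}+\tau^{-1/2}\big)\le CLd_m^{1/5}. \]
Thus $|S|\le Cd_m^{1/5}v_i$, and $I_o\le2^{Cm}d_m^{1/5}(v_i/v_j)^{1/2}$. By \eqref{eq:vol} this is at most
$d_m^{1/10}$ if $\epsilon_0$ is small enough.
\end{proof}

\subsection{A majorizing kernel}
Define the \emph{level} $\ell(p)=\max(J,\log_2|p|)$, and put $d(p)=e^{-\ell(p)^3}$. Let $\log v(p)$ be the
piecewise linear function of $\ell(p)$ that equals $\log v_j$ at $\ell=j$. Both $\log d$ and $\log v$ have
slope $O(\ell^2)$. Any positive function $W$ of $\ell$ with this property satisfies
\begin{equation}\label{eq:slow}
W(p_a)\le e^{C\ell(p_1)^2}\,W(p_{a'})\qquad\text{if $a$ and $a'$ are partners.}
\end{equation}
This is clear for $1$ and $4$. For $2$ and $3$, use $|\ell(p_2)-\ell(p_3)|\le Cp_1/p_2$ and
$\ell(p_2)^2p_1/p_2\le C\ell(p_1)^2$.

By \eqref{eq:vol} we can fix $r\ge8$, independent of $J$, such that $v^{-2/r}\le d^{-c_0/8}$. Let $r'$ be the
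conjugate exponent, and put
\[ \lambda_r=c_0/4,\qquad \lambda_{r'}=\lambda=c_0/(4r). \]
A \emph{shell} is a set $\{2^\nu\le|p|<2^{\nu+1}\}$ with $\nu\in\Z$. Define
\[ \|g\|_X=\sup_{\text{shells }\Sigma}\ \max_{q\in\{r,r'\}}
\big\|\rho^{-1}v^{1/2-1/q}d^{-\lambda_q}g\big\|_{L^q(\Sigma)}. \]
Suppose $\|g\|_X\le1$. On a shell of level $\ell$, and up to factors $e^{C\ell^2}$, interpolation gives
\begin{equation}\label{eq:sizes}
\|F\|_q\lesssim v^{1/q-1/2},\qquad \|g\|_q\lesssim\rho\,v^{1/q-1/2}d^{\lambda}\qquad(r'\le q\le r),
\end{equation}
with $d^{\lambda_r}$ in place of $d^\lambda$ when $q=r$.

\begin{lemma}\label{le:maj}
There are $\kappa>0$, independent of $J$, and a Borel function $g\ge0$ with $\|g\|_X\le1$, such that
$h=F+g$ satisfies
\begin{equation}\label{eq:maj}
G^\sharp(h)(p):=\sum_o\int_{C_o(p)}d(p_*)^{-\kappa}K_o\prod_{a\ne o}h(p_a)\,ds\le g(p)\qquad\text{for all }p.
\end{equation}
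\end{lemma}

\begin{proof}
We show that $g\ge0$ and $\|g\|_X\le1$ imply $\|G^\sharp(F+g)\|_X\le1$. The iterates of
$g\mapsto G^\sharp(F+g)$ starting from $0$ then increase to the required function.

Fix $o$, $q\in\{r,r'\}$, a shell for $p_o$, a shell for $p_*$, and a choice of $F$ or $g$ at each input.
Write $\ell_*=\ell(p_*)$ and $d_*=d(p_*)$. We shall bound the weighted $L^q$ norm of the resulting term,
without the factor $d_*^{-\kappa}$, by
\begin{equation}\label{eq:goal}
e^{C\ell_*^2}\,d_*^{3\kappa}\min(1,|p_*|).
\end{equation}
Summation over the shells of $p_*$ then gives at most $CJd_J^\kappa\le1$. If $|p_*|\le1$, both remote inputs
are $g$. Their factors $\rho$ absorb $|p_*|^{-4}$ in \eqref{eq:K} and supply the last factor of
\eqref{eq:goal}. We disregard these factors below.

By duality, the term is estimated by integrating against a function $f_o\in L^{q'}$. We use two forms of
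H\"older's inequality. Since $(p_1,p_3)$ and $(p_2,p_4)$ are coordinates with Jacobians comparable to $1$,
\begin{equation}\label{eq:H1}
\iint\prod_{a=1}^4f_a(p_a)\,dp_1dp_2\le C\|f_1\|_u\|f_3\|_u\|f_2\|_{u'}\|f_4\|_{u'}\qquad(1<u<\infty).
\end{equation}
Thus the partner of $o$ is measured in $L^q$, one remote input in $L^r$, and the other in $L^{r'}$. The
powers of $v$ from the two remote inputs cancel. Outside the fold region we may use the coordinates
$(p_1,p_2)$ and $(p_3,p_4)$ instead, so there either remote input may be given either exponent. Secondly, if
the inputs $b,c$ are packets and $a$ is the remaining input, then
\begin{equation}\label{eq:H2}
\iint f_o(p_o)f_a(p_a)\,\Phi_i(p_b)\Phi_j(p_c)\br{p_2}^{-\sigma/2}\,dp_1dp_2
\le I_o^{1/q'}I_a^{1/q}\,\|f_o\|_{q'}\|f_a\|_q.
\end{equation}
By Lemma \ref{le:pair}, both $I_o$ and $I_a$ are bounded, and at least one of them is at most
$d_{\max(i,j)}^{c_0}$.

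\emph{Case 1: the partner of $o$ carries $g$.} By \eqref{eq:slow} the weight in the norm can be moved from
$p_o$ to its partner at the cost $e^{C\ell_*^2}$. If some remote input is $g$, then \eqref{eq:H1} gives the
factor $d_*^\lambda$. Otherwise \eqref{eq:H2} gives $d_*^{c_0/r}$.

In the other cases the partner carries $F$. Write $\ell_1,\ell_2$ for the levels of $p_1,p_2$, and put
$\delta_1=d(p_1)\ge\delta_2=d(p_2)$. Let $\epsilon>0$ be a small constant. We shall obtain the bound
$\delta_2^{\epsilon\lambda}$ up to factors $e^{C\ell_2^2}$, which we suppress. This implies \eqref{eq:goal} with
$\kappa=\epsilon\lambda/4$.

\emph{Case 2: $\ell_1\ge(1-\epsilon)\ell_2$.} By \eqref{eq:vol}, the values of $v$ and of $d$ at the four points
agree up to factors $\delta_2^{-C\epsilon}$. Apart from these and the weight $d^{-\lambda_q}$, we gain the
following factors.
\begin{itemize}
\item If both remote inputs are $g$, then \eqref{eq:H1} gives $\delta_2^{\lambda_r+\lambda}$.
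\item If exactly one is $g$, then \eqref{eq:H2} with $f_a=g$ gives $\delta_2^{\lambda_q+c_0/r}$.
\item If neither is $g$, use \eqref{eq:H2} with $a\ne4$. Then $I_o$ is small, and we gain
$\delta_2^{c_0/q'}\le\delta_2^{2\lambda_q}$.
\end{itemize}
In each instance the weighted norm is at most $\delta_2^{\lambda-C\epsilon}$. We fix $\epsilon$ so that
$\lambda-C\epsilon\ge\epsilon\lambda$.

\emph{Case 3: $\ell_1<(1-\epsilon)\ell_2$ and $o\in\{1,4\}$.} We are outside the fold region, so some remote input
is $g$ by (O1). Measure it in $L^q$. The weighted norm is then at most
$(\delta_2/\delta_1)^{\lambda_q}\le\delta_2^{\epsilon\lambda}$.

\emph{Case 4: $\ell_1<(1-\epsilon)\ell_2$ and $o\in\{2,3\}$.} In the coordinates $(p_2,p_3)$, the term is an integral
operator with kernel $f_1(p_1)f_4(p_4)$ applied to $F$. By \eqref{eq:speed}, every row and column of this kernel
has $L^t$ norm at most $C\|f_1\|_{2t}\|f_4\|_{2t}$. Young's inequality for such kernels
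\cite[Theorem 0.3.1]{So} bounds the operator from $L^u$ to $L^q$ by the same quantity when $1+1/q=1/t+1/u$. Take
$(t,u)=(r/2,r')$ if $q=r$, and $(t,u)=(r',1)$ if $q=r'$. In both cases $1-1/t\ge2\lambda_q$, so the powers of $v$
combine to
\[ \big(v(p_2)/v(p_1)\big)^{1-1/t}\lesssim(\delta_2/\delta_1)^{2\lambda_q}. \]
If $f_1$ or $f_4$ is $g$, then \eqref{eq:sizes} supplies a further factor $\delta_1^{\lambda_q}$. The weighted norm
is then at most $(\delta_2/\delta_1)^{\lambda_q}\le\delta_2^{\epsilon\lambda}$. If both are $F$, then (O2) gives
$\delta_1\ge\delta_2^{1/4}$, and the weighted norm is at most $\delta_2^{\lambda_q/2}$.
\end{proof}

Below a suitable multiple of $h$, only one part of the rate $\gamma$ matters. This is the \emph{pump}
\[ \Pi(p)=\sum_{j\ge J}\int_{C_3(p)}K_3\,(n\mathbf 1_{B_j})(p_1)\,(n\mathbf 1_{B_j})(p_2)\,ds, \]
whose $j$th term is supported in $D_{j+1}$. We also single out the \emph{fold parts} of $\gamma$. These are the
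integrals with $\{o,c\}=\{3,4\}$ and $b\in\{1,2\}$, restricted to the fold region. They carry a minus sign.

\begin{lemma}\label{le:rate}
Suppose $0\le n\le e^{\ell^{3/2}}h$. After removal of $\Pi$ and the fold parts, the integrals in $\gamma(p)$, taken
without signs, have sum at most $e^{-J}\br p^{-\sigma/2}$. If $p\in\bigcup_jB_j$, the fold parts satisfy the same
bound. In particular
\[ \gamma\le\Pi+e^{-J}\quad\text{everywhere},\qquad |\gamma-\Pi|\le2^{-\sigma j/2}\quad\text{on }B_j. \]
\end{lemma}

\begin{proof}
Extract the factor $\br p^{-\sigma/2}$ from \eqref{eq:K}, fix a shell for $p_*$, and split $h=F+g$. It suffices to
bound each term by $e^{-\ell(p_*)^2}\min(1,|p_*|)$. One of the two inputs is remote. If $|p_*|\le1$, its factor
$\rho$ accounts for the powers of $|p_*|$.

Suppose both inputs are packets, with larger level $m$. Lemma \ref{le:pair} gives the bound $d_m^{c_0}$ or
$C(d_m/d_{m-1})^{1/2}\le e^{-1.4m^2}$, and either suffices. The only exception is that of equal levels with
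$4\notin\{o,b,c\}$. The inputs then have equal signs, so they are $p_1,p_2$, and the term belongs to $\Pi$.

Suppose next that some input is $g$ and that the term is not a fold part. By \eqref{eq:speed} we can label the
inputs so that $p_b$ has speed comparable to $1$ and $|p_c|\le C|p_b|$. The speed of $p_c$ is at least a constant
times $|p_c/p_b|^3$. Measure the first input in $L^{r'}$ and the second in $L^r$. The Jacobian factor
$|p_b/p_c|^{3/r}$ is absorbed by the factors $\rho$ and by $e^{C\ell(p_b)^2}$. By \eqref{eq:vol} and
\eqref{eq:sizes} we obtain the sufficient bound
\[ e^{C\ell(p_b)^2}\big(v(p_b)/v(p_c)\big)^{1/2-1/r}d(p_c)^\lambda\le e^{C'\ell(p_b)^2}d(p_b)^\lambda. \]

Finally consider a fold part with $p\in B_j$. In the fold region $|p_4/p_3|=p_1p_2/Q\in[2/7,1/3]$. This interval
contains no power of $2$, so $F(p_c)=0$. By \eqref{eq:speed}, $\int|dp_c/ds|^{-1/2}ds\le C2^j$. H\"older's inequality
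therefore bounds the norm of $g(p_c)$ in $L^{r/3}(ds)$ by $C2^j\|g\|_r$, where the last norm is taken over the shells
concerned. Measuring $h(p_b)$ with the conjugate exponent, we bound the fold part by
\[ e^{Cj^2}\,v_j^{1/2-3/r}\,v_j^{1/r-1/2}\,d_j^{c_0/4}\le e^{Cj^2}d_j^{c_0/8}. \qedhere \]
\end{proof}

\subsection{Protecting the late packets}
For $j>J$ put $x=4^{j-1}k$, where $k=\sgn(p)p^{-2}$. In this variable the centers $z_i$ with $i<j$ are nonzero
integers. Let $\eta=\kappa/50$, and define a height and a weight by
\[ H_j(p)=\max\Big(2,\ |x|,\ \frac1{\dist(x,\Z\setminus\{0\})}\Big),\qquad
\vartheta_j(p)=\min\Big(1,\ \frac{\log_2H_j(p)}{\sqrt j}\Big)^{\eta j^3}. \]
Then
\begin{equation}\label{eq:sites}
\vartheta_j=j^{-\eta j^3/2}\ \text{ on }D_i\text{ if }i\ge j,\qquad \vartheta_j=1\ \text{ on }D_i\text{ if }J\le i<j.
\end{equation}
Indeed, $|x|\le1/2$ in the first case. In the second, $|x|\ge4^{j/2-2}$ if $i\le j/2$, while $x$ is within $2^{-j}$ of
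a nonzero integer if $i>j/2$.

\begin{lemma}\label{le:height}
For every quartet, every $o$ and every $j>J$,
\[ \min_{a\ne o}\vartheta_j(p_a)\le2\,d(p_*)^{-\kappa/2}\,\vartheta_j(p_o). \]
\end{lemma}

\begin{proof}
We may assume that $H=H_j(p_o)<2^{\sqrt j}$. By \eqref{eq:add} and \eqref{eq:order},
\begin{equation}\label{eq:refl}
\tfrac14|x_2|\le|x_3|\le|x_2|\le|x_1|\le|x_4|\le\tfrac94|x_1|,\qquad
|x_2+x_3|\le2|x_2|\frac{p_1}{p_2}=\frac{2|x_2|^{3/2}}{|x_1|^{1/2}}.
\end{equation}
We first show that some input has height at most $H^{20}$. Suppose that some $|x_a|$ exceeds $H^{20}$. Then
$o\in\{2,3\}$ and $|x_2+x_3|\le24H^{-17/2}\le1/(2H)$, so the partner of $o$ has height at most $4H$.

Suppose instead that all $|x_a|\le H^{20}$ and that all three inputs have height greater than $H^{20}$. Then they lie
within $H^{-20}$ of nonzero integers. By conservation of momentum, $x_o$ is within $3H^{-20}<1/H$ of an integer, which
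must be $0$. Its partner then has modulus at most $12H^{-20}<1/2$, a contradiction.

It follows that $\min_a\vartheta_j(p_a)\le20^{\eta j^3}\vartheta_j(p_o)$. This proves the lemma when $\ell(p_*)>j/2$,
because $8\eta\log20<\kappa/2$.

If $\ell(p_*)\le j/2$, then $|p_o|\ge2^{j-1-\sqrt j/2}>|p_*|$, so $o\in\{2,3\}$. Now \eqref{eq:refl} gives
$|x_2+x_3|\le2^{-j/3}$. The partner of $o$ therefore has height at most $(1+2^{-j/4})H$, and weight at most
$2\vartheta_j(p_o)$.
\end{proof}

\subsection{The cascade}
Put $M_j=\exp(j^{5/4})$. Our datum is
\[ n_0=\sum_{j\ge J}A_j(0)\Phi_j,\qquad A_J(0)=M_J/2,\qquad A_j(0)=j^{-\eta j^3/2}\quad(j>J). \]
Each fixed derivative of $\Phi_j$ with respect to $k$ is $O(e^{Cj^3})$, with $C$ depending on its order. Hence $n_0$ is a
smooth compactly supported function of $k$ that vanishes to infinite order at $0$. Let $n$ be its maximal solution, and
define
\[ \Gamma_{J-1}=0,\qquad \Gamma_j(t)=\Pi(t,z_{j+1}),\qquad A_j(t)=A_j(0)\exp\int_0^t\Gamma_{j-1}\qquad(j\ge J). \]
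The amplitudes $A_j$ are nondecreasing.

\begin{definition}
A time $T<\min(T^*,1)$ is \emph{good} if the following hold for all $j\ge J$ and $0\le t'\le t\le T$:
\begin{enumerate}
\item[(i)] $\int_{t'}^t(\gamma-\Gamma_{j-1})\le1$ on $D_j$, and $\int_{t'}^t\gamma\le1$ outside $\bigcup_iD_i$;
\item[(ii)] $\big|\int_0^t(\gamma-\Gamma_{j-1})\big|\le j^{-5}$ on $\supp\Phi_j$;
\item[(iii)] $A_j(t)\le M_j$;
\item[(iv)] $\int_0^t\Gamma_j\le1+\int_0^tA_j^2$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{le:upper}
If $T$ is good and $t\le T$, then $n(t)\le e^{\ell^{3/2}}h$, and
\begin{equation}\label{eq:shape}
0\le n(t)-A_j(0)\,\Phi_j\,e^{\int_0^t\gamma}\le A_j(t)\,g\qquad\text{on }D_j.
\end{equation}
Moreover $\theta_j(t)=\min(1,A_j(t))$ is nonincreasing in $j$.
\end{lemma}

\begin{proof}
If $A_j(t)\le1$, then (iv) gives $A_{j+1}(t)\le e^2A_{j+1}(0)\le A_j(0)\le A_j(t)$. This proves the last assertion.

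Put $\Theta_J=1$ and $\Theta_j(t,p)=\max(\theta_j(t),\vartheta_j(p))$ for $j>J$. Let $\log\Xi(t,p)$ be the piecewise linear
function of $\ell(p)$ that equals $\log\max(1,A_j(t))$ at $\ell=j$. These weights are nondecreasing in $t$. By (iii),
$1\le\Xi\le\exp((\ell+1)^{5/4})$, and $\Xi$ satisfies \eqref{eq:slow}. By \eqref{eq:sites}, on $D_j$ we have
\begin{equation}\label{eq:onD}
\Theta_j=\theta_j\le\Theta_i\quad\text{for all }i,\qquad A_j/2\le\Xi\,\theta_j\le2A_j.
\end{equation}

We claim that every Picard iterate $u$ of \eqref{eq:duhamel} satisfies $u\le10\,\Xi\,\Theta_jh$ for all $j$. Assume this
for one iterate. The product of the three factors $\Xi$ in $G(u)$ is at most $e^{C\ell(p_*)^2}\Xi(p_o)$. By Lemma
\ref{le:height}, the product of the factors $\Theta_j$ is at most $2d(p_*)^{-\kappa/2}\Theta_j(p_o)$. Thus \eqref{eq:maj} gives
\[ G(u)\le\tfrac1{10}\,\Xi\,\Theta_j\,g\qquad\text{for all }j. \]
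Outside $\bigcup_iD_i$ the datum vanishes, and (i) shows that the next iterate is at most $\Xi\Theta_jg$. On $D_j$, (i) gives
$e^{\int_{t'}^t\gamma}\le eA_j(t)/A_j(t')$. By \eqref{eq:onD}, the integral term of \eqref{eq:duhamel} is then at most $A_j(t)g$.
So the next iterate is at most $eA_jh\le10\,\Xi\,\Theta_ih$ on $D_j$, for every $i$. This proves the claim, and the lemma
follows by passing to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $T$ be good. We show that (i)--(iv) hold with room to spare. By (ii), \eqref{eq:shape} and \eqref{eq:sizes},
\[ (n\mathbf 1_{B_j})(t,z_j+y)=A_j(t)f(y),\qquad f=\varphi+\psi,\quad \varphi=\Phi_j(z_j+\cdot),\quad \|\psi\|_2\le3j^{-5}. \]
On $B_j\times B_j$ the kernel is $K_3=2w_j(1+O(d_j))$, with constants $w_j\asymp2^{-(2+2\sigma)j}$. The additive law
\eqref{eq:add} therefore gives
\[ \Pi(t,z_{j+1}-y)=w_jA_j^2\,(1+O(d_j))\,(f*f)(y)\qquad(|y|\le4d_j). \]
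Since $\varphi$ is even and $\|\varphi\|_2=1$, we have $f*f\le1+Cj^{-5}$ and $(f*f)(0)\ge1-Cj^{-5}$. Hence
\begin{equation}\label{eq:pump}
\tfrac12w_jA_j^2\le\Gamma_j\le2w_jA_j^2\le A_j^2,\qquad \Pi\le(1+Cj^{-5})\Gamma_j\quad\text{on }D_{j+1}.
\end{equation}
On the next packet the error is squared. Indeed $f*f=\varphi*(\varphi+2\psi)+\psi*\psi$. The first term varies by $O(e^{-j^2})$
on $E(2d_{j+1})$ by \eqref{eq:inv}, and the second is at most $\|\psi\|_2^2$ in absolute value. Thus
\begin{equation}\label{eq:square}
|\Pi-\Gamma_j|\le Cj^{-10}\,\Gamma_j\qquad\text{on }\supp\Phi_{j+1}.
\end{equation}
The total amplification is limited by (iii):
\begin{equation}\label{eq:total}
\int_0^T\Gamma_j\le\log\frac{M_{j+1}}{A_{j+1}(0)}\le j^4.
\end{equation}

Combine \eqref{eq:pump}--\eqref{eq:total} with Lemma \ref{le:rate}. The integrals in (i) are at most $C/J+e^{-J}\le1/2$. The
integral in (ii) is at most $Cj^{-6}+2^{-\sigma j/2}\le j^{-5}/2$. Condition (iv) holds without the term $1$. For (iii) with
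$j>J$, we have
\[ (A_j^2)'=2\Gamma_{j-1}A_j^2\le4w_{j-1}M_{j-1}^2A_j^2\le CM_{j-1}^2\Gamma_j. \]
Hence $A_j(T)^2\le1+Cj^4M_{j-1}^2\le M_j^2/4$. Also $A_J=M_J/2$ at all times.

The set of good times is an interval containing $0$, and it is closed in $[0,\min(T^*,1))$. It is also open there. To see this,
note that by Proposition \ref{pr:local} the function $\br p^\sigma(|\gamma|+\Pi)$ is bounded on each compact subinterval of
$[0,T^*)$. Over an additional time $\Delta$, the integrals of $\gamma$ change by $O(\Delta)$. On $D_j$ they change by
$O(2^{-\sigma j}\Delta)$, as do the integrals of $\Gamma_{j-1}$ and $\Gamma_j$. For small $\Delta$ these changes are within the
margins just obtained, uniformly in $j$. So every $T<\min(T^*,1)$ is good.

Finally, \eqref{eq:pump} and \eqref{eq:total} with $j=J$ give $Tw_JM_J^2/8\le J^4$ for every good $T$. For large $J$ this forces
$T\le1/2$. Therefore $T^*\le1/2$, and the remaining assertions follow from Proposition \ref{pr:local}.
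\end{proof}

\section{Behavior at the blow-up time and relation to condensation}\label{sec:4}

We return to the variable $k$. The estimates of Section \ref{sec:3} hold up to $T^*$. They show that the spectrum becomes large
on sets so thin that they carry almost no wave action.

\begin{theorem}\label{th:profile}
The solution constructed in Section \ref{sec:3} has the following properties.
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$ and $2<q\le\infty$, $\|n(t)\|_{L^q(-\varepsilon,\varepsilon)}\to\infty$ as $t\to T^*$.
\item[(b)] For every $m\ge0$, $\displaystyle\sup_{t<T^*}\int\big(|k|^{-m}+|k|\big)\,n(t,k)\,dk<\infty$.
\end{enumerate}
In particular no wave action concentrates at $k=0$, and no energy $\int|k|^{1/2}n\,dk$ escapes to infinity.
\end{theorem}

\begin{proof}
(a) We claim that each $A_j$ exceeds $1$ before time $T^*$. Suppose that this fails for some $j$. By Lemma \ref{le:upper}, or
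directly by (iv), $A_i\le1$ on $[0,T^*)$ for all $i\ge j$. By (iii) and \eqref{eq:pump}, $\Pi$ is then bounded.

In each integral of $G(n)$, estimate one input by $C\|n\|_Y\rho(p)$. If $o\in\{3,4\}$ and the quartet is in the fold region,
choose the other member of $\{3,4\}$. Otherwise choose the partner of $o$. The two remaining inputs never form a fold part, so
Lemma \ref{le:rate} yields
\[ \partial_tn\le C\,(1+\sup\Pi)\,\|n\|_Y\,\rho. \]
Gronwall's inequality now bounds $\|n\|_Y$ on $[0,T^*)$, contrary to Theorem \ref{th:main}. This proves the claim.

By (ii) and \eqref{eq:shape}, for each $j$ we have $n(t)\ge\Phi_j/2$ when $t$ is near $T^*$. The norm of $\Phi_j$ in $L^q(dk)$ is
comparable to $2^{-3j/q}v_j^{1/q-1/2}$, which tends to infinity when $q>2$.

(b) We have $n\le e^{\ell^{3/2}}h$ and $|dk|=2|p|^{-3}|dp|$. By \eqref{eq:vol} and \eqref{eq:sizes} with $q=r'$, the action in the
shell $|p|\asymp2^\nu$ is $O(e^{-\nu^3/4})$ as $\nu\to\infty$ and $O(2^{5\nu})$ as $\nu\to-\infty$. Since $|k|\asymp4^{-\nu}$ on this
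shell, the integral in (b) is bounded uniformly in $t$.
\end{proof}

\begin{remark}
If $n(t,k)$ solves \eqref{eq:mmt}, then so does $\varepsilon n(\varepsilon^2t,k)$. Every positive multiple of $n_0$ therefore blows
up, and no smallness condition in any norm guarantees a global solution in $Y$. We do not claim that the blow-up is stable under
perturbation of the datum.
\end{remark}

\begin{remark}
The dispersion law $|k|^{1/2}$ enters through the additive identity \eqref{eq:add}. The restriction $-1/8<\beta\le0$ enters through
\eqref{eq:K}. It makes the collision rates bounded at high frequency and decaying at low frequency, without any cancellation
between gain and loss. Other exponents are not treated here.
\end{remark}

\end{document}
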